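\documentclass[a4paper,12pt]{article}
\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{hyperref}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title{Almost positively curved metrics which cannot be perturbed to positive curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}



\maketitle

\begin{abstract}
In each dimension $4n-1\geq 7$, we find a closed simply connected manifold with a metric whose sectional curvature is positive on an open dense set, but which is not a $C^3$ limit of positively curved metrics. In fact, every non-negatively curved metric close to it contains a totally geodesic product $S^1\times S^2$. Thus the perturbative form of the Deformation Conjecture fails for simply connected manifolds. No symmetry is assumed of the perturbations.
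\end{abstract}

\section{Introduction}

A natural way to look for a metric of positive sectional curvature is to start from a non-negatively curved metric with few zero-curvature planes and perturb it. This strategy has recently had great success, for example on $S^2\times S^2$ \cite{BH}, on $S^2\times S^3$ and $S^3\times S^3$ \cite{GFL1,GFL2}, and on the Gromoll--Meyer sphere \cite{Ou}. It is therefore important to know whether it can fail.

The most promising starting points are the following. A non-negatively curved metric is \textit{quasi-positively curved} if there is a point at which all $2$-planes have positive curvature, and \textit{almost positively curved} if such points are dense. By theorems of Aubin and Ehrlich \cite{Au,Eh}, a metric on a closed manifold whose Ricci curvature is non-negative, and positive at one point, can be perturbed to one with positive Ricci curvature. The corresponding expectation for sectional curvature is known as the Deformation Conjecture. It has an existence form, that the manifold admits some positively curved metric, and a perturbative form, that such metrics can be found arbitrarily close to the given one.

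Wilking \cite{Wi} disproved both forms, with $\R P^2\times \R P^3$ among the counterexamples, and further ones are given in \cite{GL}. These rely on Synge's theorem. They say nothing about the universal covers, where a perturbation is free to break the deck symmetry. For simply connected manifolds, Petersen and Wilhelm \cite{PW} showed that their almost positively curved metric on $T^1S^4$ has no perturbation which is positive to first order. However, such obstructions can disappear at higher order, as they do in \cite{BH}. Ziller \cite{Zi} asks whether a flat torus is sometimes a true obstruction to deformation. If no positivity is required of the initial metric, there are easy examples: a product of two Berger spheres with short fibers violates Klingenberg's injectivity radius estimate, and so does every nearby metric. But this product has zero-curvature planes at every point. To our knowledge, no quasi-positively curved metric on a closed simply connected manifold was known to lie outside the closure of the positively curved ones.

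We give almost positively curved examples. For $n\geq 2$, let
$$W_n = U(n+1)/H,\qquad H=\{\diag(z,\overline z,A): z\in S^1,\ A\in U(n-1)\}.$$
This manifold has dimension $4n-1$, and $W_2$ is the exceptional Aloff--Wallach space. Let $E_0$ be the Eschenburg space obtained by dividing $SU(3)$ by the free action $z\ast a=\diag(z,z,1)\,a\,\diag(1,1,\overline z^2)$. All of these manifolds are simply connected.

\begin{theorem}\label{main}
Let $M$ be one of the manifolds $W_n$, $E_0$, or $Sp(3)/Sp(1)^2$. Then $M$ has an almost positively curved metric $g$ with the following property. Every non-negatively curved metric which is sufficiently close to $g$ in the $C^3$ topology contains a totally geodesic submanifold isometric to the Riemannian product of a circle and a $2$-sphere. In particular, no metric in some $C^3$ neighborhood of $g$ is positively curved.
\end{theorem}

Thus the perturbative form of the conjecture is false for simply connected manifolds. The $2$-sphere need not be round, but it has a closed geodesic, so every nearby non-negatively curved metric contains an immersed totally geodesic flat torus. This answers Ziller's question affirmatively, even within almost positive curvature. On $E_0$, all zero-curvature planes of $g$ occur along a single submanifold of codimension two. The theorem does not decide the existence form of the conjecture, since these manifolds may have positively curved metrics far from $g$.

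That the manifolds in Theorem \ref{main} admit almost positive curvature is due to Wilking \cite{Wi}, Kerin \cite{Ke}, and DeVito \cite{DV}, respectively. It is an observation central to \cite{DV} that metrics made by Wilking's doubling trick keep so much symmetry that their curvature can be read off from a two-dimensional disk. In each of our examples we find a copy of $S^1\times S^2$ which is fixed by a circle of isometries. This only obstructs perturbations which preserve the circle. We spend the remaining symmetry on two further Cheeger deformations, which make the obstruction apply to all perturbations. The tool for this is the following rigidity theorem.

\begin{theorem}\label{main2}
Given $d\in \mathbb N$ and $\Lambda,\theta>0$, there is an $\ell_0>0$ with the following property. Let $(M^d,g)$ be a closed Riemannian manifold with a totally geodesic submanifold $\Sigma$ isometric to $(\R/\ell\Z)\times N$, where $\ell\leq \ell_0$ and $N$ is closed and connected. Suppose that
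\begin{enumerate}
\item[(a)] $N$ has no non-zero Killing field,
\item[(b)] the curvature tensor of $M$ has norm less than $\Lambda$ at the points of $\Sigma$, and
\item[(c)] parallel transport $P$ around each circle $(\R/\ell\Z)\times\{y\}$ satisfies $|P\xi-\xi|\geq\theta|\xi|$ for all vectors $\xi$ normal to $\Sigma$.
\end{enumerate}
Then every non-negatively curved metric sufficiently $C^3$ close to $g$ has a totally geodesic submanifold isometric to the product of a circle and $N$, for some metric on $N$.
\end{theorem}

The proof applies Bochner's formula on a nearby minimal submanifold, and controls the second fundamental form with the Codazzi equation. The absence of Killing fields already appears as a rigidity hypothesis in the work of Bourguignon, Deschamps and Sentenac \cite{BDS} on deformations of product metrics.

The paper is organized as follows. In Section \ref{geo}, we describe the initial metrics and locate $S^1\times S^2$ in each example. In Section \ref{deform}, we carry out the two Cheeger deformations and derive Theorem \ref{main} from Theorem \ref{main2}. In Section \ref{rigid}, we prove Theorem \ref{main2}.

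\section{The examples and their geometry}\label{geo}

\subsection{Background}

We use Cheeger deformations \cite{Ch} in the following form, where $g^{-1}$ denotes the metric induced on covectors.

\begin{lemma}\label{cheeger}
Suppose a compact Lie group $L$ acts isometrically on a non-negatively curved manifold $(M,g)$. Give $L$ a left invariant metric of non-negative curvature, and let $K_1,\dots,K_r$ be the Killing fields on $M$ induced by an orthonormal basis of its Lie algebra. Then the metric $\widetilde g$ defined by
$$\widetilde g^{-1}=g^{-1}+\sum_i K_i\otimes K_i$$
is non-negatively curved, and is positively curved at every point where $g$ is. Isometries of $g$ which commute with $L$ are isometries of $\widetilde g$.
\end{lemma}

\begin{proof}
The map $M\times L\rightarrow (M,\widetilde g)$, $(p,b)\mapsto b^{-1}p$, is a Riemannian submersion. The horizontal space at $(p,1)$ projects isomorphically onto the first factor $T_pM$. The curvature statements now follow from O'Neill's formula \cite{On}, and the last one is clear from the definition of $\widetilde g$.
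\end{proof}

Now let $G$ be $U(m)$ or $SU(m)$, with bi-invariant metric $\langle\cdot,\cdot\rangle_0$. Fix a unit vector $e\in\C^m$, let $K\subseteq G$ be the stabilizer of the line $\C e$, and write $\mathfrak g=\mathfrak k\oplus\mathfrak p$. Cheeger deforming in the direction of $K$ gives a left invariant, right $K$-invariant metric $\langle \cdot,\cdot\rangle_1=\langle\phi\,\cdot,\cdot\rangle_0$ of non-negative curvature. Here $\phi$ is the identity on $\mathfrak p$ and a constant in $(0,1)$ on $\mathfrak k$.

By a result of Eschenburg, recalled in \cite[Section 2.1]{DV}, the plane spanned by $\phi^{-1}X$ and $\phi^{-1}Y$ has zero curvature only if $[X,Y]=[X_\mathfrak p,Y_\mathfrak p]=0$. Since $G/K=\C P^{m-1}$ is positively curved, $X_\mathfrak p$ and $Y_\mathfrak p$ are then dependent over $\R$. In other words:
\begin{equation}\label{flat}
\begin{gathered}
\operatorname{span}\{X,Y\}\text{ is abelian, and}\\
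\text{one of its non-zero elements has $e$ as an eigenvector.}
\end{gathered}
\end{equation}

For a closed subgroup $H\subseteq K$, Wilking's doubling trick \cite{Wi} equips $G/H$ with the metric for which
$$(G\times G,\langle\cdot,\cdot\rangle_1+\langle\cdot,\cdot\rangle_1)\rightarrow G/H,\qquad (a_1,a_2)\mapsto a_1^{-1}a_2H,$$
is a Riemannian submersion. This metric is non-negatively curved and invariant under left multiplication by $K$. After left translation, the horizontal vectors at $(a^{-1},1)$ are the pairs $(-\phi^{-1}Ad_aX,\phi^{-1}X)$ with $\langle X,\mathfrak h\rangle_0=0$; see \cite[Section 2.1]{DV}. Applying \eqref{flat} in both factors gives the following.

\begin{lemma}\label{double}
Suppose there is a zero-curvature plane at $aH$. Then there is a two-dimensional abelian subspace $\mathfrak a\subseteq \mathfrak g$, orthogonal to $Ad_a\mathfrak h$, which contains a non-zero element with eigenvector $ae$ and a non-zero element with eigenvector $e$.
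\end{lemma}

\subsection{Applications to our examples}

Call an isometric action of $SU(2)\times S^1\times S^1$ on $M$ \textit{admissible} if the fixed point set of the last circle has a component $\Sigma\cong S^1\times S^2$ such that $SU(2)$ acts only on the factor $S^2$, in the standard way, and the first circle acts only on the factor $S^1$, by non-trivial rotations.

\begin{proposition}\label{examples}
Each of $W_n$, $E_0$, and $Sp(3)/Sp(1)^2$ has an almost positively curved metric with an admissible action.
\end{proposition}

We treat the three cases in turn. For the first two, we include short proofs of almost positivity, so that the symmetries of the metrics are visible.

\begin{proof}[Proof for $W_n$]
We take $G=U(n+1)$ and $e=e_1$, and use the doubled metric. A point of $W_n$ is an orthonormal pair $(x,y)$ in $\C^{n+1}$, modulo $(x,y)\sim(zx,\overline zy)$. The $K$-invariant functions
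$$r=|x^\ast e|\quad\text{and}\quad s=|y^\ast e|$$
map $W_n$ onto a quarter disk. As in \cite{DV}, we show that the points with zero-curvature planes lie over finitely many curves in this disk.

Let $\mathfrak a$ be as in Lemma \ref{double}. Orthogonality to $Ad_a\mathfrak h$ means that each $X\in\mathfrak a$ has $x^\ast Xx=y^\ast Xy$ and has zero compression to $\{x,y\}^\bot$. So $\mathfrak a$ has a basis
\begin{align*}
Y&=i\alpha(xx^\ast+yy^\ast)+vy^\ast-yv^\ast,\\
X&=X'+ux^\ast-xu^\ast,\qquad X'=i\alpha'(xx^\ast+yy^\ast)+v'y^\ast-yv'^\ast,
\end{align*}
with $\alpha,\alpha'\in\R$, $u\bot x$, and $v,v'\bot x,y$. The equation $[X,Y]=0$ splits into $[X',Y]=0$ and $Yu=i\alpha u$.

Applying $[X',Y]$ to $y$ shows that $\alpha v'=\alpha'v$ and that $v'^\ast v$ is real. If $\alpha\neq0$, it follows that $X'\in\R Y$. If $\alpha=0$, then $v\neq 0$ and $\alpha'=0$, and applying $[X',Y]$ to $v$ gives $|v|^2v'=(v'^\ast v)v$. So again $X'\in\R Y$. We may therefore assume that $X'=0$ and $|u|=1$.

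Let $A=c_1X+c_2Y\neq 0$ satisfy $Ae=i\mu e$. There are two cases.

Suppose first that $\alpha=0$, and normalize so that $|v|=1$. Then $Yu=0$ says that $x,u,y,v$ are orthonormal. If $\mu=0$, then $r=0$ or $s=0$, according as $c_1\neq 0$ or $c_2\neq0$. If $\mu\neq0$, then $e$ lies in the span of $x,u,y,v$. Comparing components in $Ae=i\mu e$ gives $|u^\ast e|=r$ and $|v^\ast e|=s$, so $r^2+s^2=1/2$.

Now suppose that $\alpha\neq0$, and write $u=cy+u'$ with $u'\bot x,y$. Then $Yu=i\alpha u$ reads $v^\ast u'=0$ and $cv=i\alpha u'$. Since $u\neq 0$, this forces $v=u'=0$. Thus $A$ vanishes on $\{x,y\}^\bot$, and has the matrix
$$\begin{bmatrix} i\alpha c_2&-c_1\overline c\\ c_1c& i\alpha c_2\end{bmatrix},\qquad |c|=1,$$
in the basis $x,y$. If $\mu\neq0$, then $r^2+s^2=1$. If $\mu=0$, then $(x^\ast e,y^\ast e)$ is in the kernel of this non-zero matrix, which implies $r=s$.

Hence zero-curvature planes occur only where
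$$r^2s^2(r^2-s^2)(2r^2+2s^2-1)(r^2+s^2-1)=0.$$
This is the zero set of a non-zero real analytic function on $W_n$, so the metric is almost positively curved.

Let $\C^2=\operatorname{span}\{e_2,e_3\}$. We let $SU(2)$ and the first circle act on $\C^2$, the circle by scalars, and we let the last circle act by scalars on $(\C^2)^\bot$. These groups commute and lie in $K$. The fixed point set of the last circle is
$$\Sigma=\{[x,y]:x,y\in\C^2\},$$
which lies over the corner $r=s=0$. The map $[x,y]\mapsto(\det(x,y),\C x)$ identifies $\Sigma$ with $S^1\times\C P^1$, and shows that the action is admissible.
\end{proof}

\begin{proof}[Proof for $E_0$]
We take $G=SU(3)$ and $e=e_3$, and give $E_0$ the metric induced by $\langle\cdot,\cdot\rangle_1$. Suppose there is a zero-curvature plane at $[a]$, and put $x=ae$. By \eqref{flat}, there is a Cartan subalgebra of $\mathfrak{su}(3)$ which is orthogonal to the vertical vector $i(I-ee^\ast-2xx^\ast)$ and contains a non-zero element with eigenvector $x$.

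Let $f_1,f_2,f_3$ be an orthonormal basis which diagonalizes this subalgebra. Orthogonality gives $|f_j^\ast e|^2+2|f_j^\ast x|^2=1$ for each $j$. The eigenvector condition gives $f_j^\ast x=0$ for some $j$. Then $e\in\C f_j$, so $a_{33}=e^\ast x=0$. Thus the metric is positively curved outside the codimension two submanifold $\{a_{33}=0\}$.

Let the last circle act by $a\mapsto\diag(1,1,w)\,a\,\diag(\overline w,1,1)$. Its fixed points in $SU(3)$ are the matrices with $|a_{31}|=1$. Such a matrix is determined by its upper right block $A\in U(2)$, and the circle defining $E_0$ acts by $A\mapsto A\diag(z,\overline z)$. So these matrices project onto a component $\Sigma\cong U(2)/\{\diag(z,\overline z)\}$ of the fixed point set in $E_0$. Left multiplication by $\diag(B,\det B^{-1})$, for $B\in U(2)$, commutes with both circles. It supplies $SU(2)$ and the first circle, exactly as for $W_n$.
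\end{proof}

\begin{proof}[Proof for $Sp(3)/Sp(1)^2$]
A point of this space is an orthogonal triple $(L_1,x,L_3)$, consisting of a unit vector $x\in\mathbb H^3$ and two quaternionic lines. By \cite[Theorem 1.1 and Section 2.2]{DV}, there is an almost positively curved metric which is invariant under $Sp(2)\times Sp(1)$ acting on the left, and under $Sp(1)$ acting on $x$ by right multiplication.

Let the last circle act by
$$(L_1,x,L_3)\mapsto (DL_1,\,Dx\overline z^2,\,DL_3),\qquad D=\diag(z,z,z^2).$$
At a fixed point, $x=(0,0,w)$ with $w\in S^1\subseteq \C$, and $L_1$ lies in $\C P^1\subseteq \mathbb HP^1$. So the fixed point set is $S^1\times\C P^1$. We take the standard $SU(2)\subseteq Sp(2)$, and let the first circle multiply $x$ on the right by unit complex numbers. This action is admissible.
\end{proof}

\section{Two further deformations}\label{deform}

Let $(M,g_0)$ be almost positively curved, with an admissible action. The submanifold $\Sigma$ is totally geodesic, being a fixed point component. By invariance, it is the product of a circle and a round sphere. We now deform $g_0$ until $\Sigma$ satisfies the hypotheses of Theorem \ref{main2}.

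The first deformation removes the Killing fields of the sphere. Let $K_1,K_2,K_3$ be the Killing fields given by the standard basis of $\mathfrak{su}(2)$, scaled so that they are the unit speed rotations of $S^2\subseteq\R^3$ about the coordinate axes. Choose distinct $\lambda_1,\lambda_2,\lambda_3$ close to $1$, and put
$$g_1^{-1}=g_0^{-1}+\sum_i\lambda_iK_i\otimes K_i.$$
This is the deformation of Lemma \ref{cheeger} for a nearly round left invariant metric on $SU(2)$. So $g_1$ is almost positively curved, both circles still act isometrically, and $\Sigma$ is still totally geodesic. The round metric on $S^2$ is dual to a multiple of $\sum K_i\otimes K_i$. Hence $(\Sigma,g_1)$ is the product of a circle and the surface $N=(S^2,h_N)$, where
$$h_N^{-1}=\sum_i\mu_iK_i\otimes K_i$$
and the $\mu_i$ are distinct.

\begin{lemma}\label{nokilling}
The surface $N$ has no non-zero Killing field.
\end{lemma}

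\begin{proof}
The three coordinate reflections are isometries. Their fixed circles are therefore closed geodesics, and they have the distinct lengths $2\pi/\sqrt{\mu_i}$. In particular, $N$ is not round. If it had a non-zero Killing field, the identity component of its isometry group would be a circle with two fixed points. The reflections would preserve this pair of points, so the pair would lie on a coordinate axis. Two of the three geodesics would pass through the pair, and would be interchanged by a rotation. This contradicts the fact that their lengths differ.
\end{proof}

The second deformation shortens the circle while twisting the normal bundle $\nu$ of $\Sigma$. Let $T_0$ and $Z$ generate the first and last circle. Let $s_0$ be the time the flow of $T_0$ takes to go once around the circle factor of $\Sigma$. The time $s_0$ map of $T_0$ has finite order, fixes $\Sigma$ pointwise, and commutes with $Z$. Since $\Sigma$ is a component of the zero set of $Z$, the bundle $\nu$ splits into finitely many complex subbundles, on each of which $Z$ has a weight $m\neq0$ and this map acts by a constant $e^{ic}$.

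Choose a rational number $\kappa$ such that $c+\kappa s_0m\notin2\pi\Z$ for each of these pairs $(c,m)$. Put $T=T_0+\kappa Z$, and let $\psi_s$ be its flow. Then $\psi_{s_0}$ fixes $\Sigma$ pointwise, and there is a $\theta>0$ with
\begin{equation}\label{twist}
|d\psi_{s_0}\xi-\xi|\geq2\theta|\xi|\quad\text{for all }\xi\in\nu.
\end{equation}
For $t>0$, define $\widehat g_t$ by
$$\widehat g_t^{-1}=g_1^{-1}+t\,T\otimes T.$$
By Lemma \ref{cheeger}, each $\widehat g_t$ is almost positively curved, and $\Sigma$ is totally geodesic in it. As $T$ is tangent to the circle factor of $\Sigma$, neither $N$ nor the Euclidean bundle $\nu$ depends on $t$, while the length $\ell_t$ of the circle tends to $0$.

\begin{lemma}\label{collapse}
As $t\rightarrow\infty$, the curvature of $\widehat g_t$ remains bounded along $\Sigma$. For large $t$, hypothesis (c) of Theorem \ref{main2} holds with the constant $\theta$ of \eqref{twist}.
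\end{lemma}

\begin{proof}
The first statement is the usual collapse with bounded curvature \cite{CG}. Near a point of $\Sigma$, choose coordinates $(s,y)$ with $T=\partial_s$. Write $g_1=\gamma+f^2(ds+a)^2$, where the metric $\gamma$, the function $f>0$, and the $1$-form $a$ involve only $y$. With $s=\sqrt t\,\sigma$, we have
$$\widehat g_t=\gamma+\frac{tf^2}{1+tf^2}\left(d\sigma+t^{-1/2}a\right)^2.$$
The coefficients are independent of $\sigma$, and converge smoothly to those of $\gamma+d\sigma^2$. So the curvature stays bounded. Since $T=t^{-1/2}\partial_\sigma$, we also have $|\nabla T|\rightarrow0$. Both statements are uniform on $\Sigma$, by compactness.

For $\xi\in\nu$, the covariant derivative of $s\mapsto d\psi_s\xi$ is $\nabla_{d\psi_s\xi}T$. Hence parallel transport around the circle differs from $d\psi_{s_0}$ by at most $s_0\sup_\Sigma|\nabla T|$. The second statement now follows from \eqref{twist}.
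\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Start with the metric of Proposition \ref{examples}. By Lemmas \ref{nokilling} and \ref{collapse}, for large $t$ the metrics $\widehat g_t$ satisfy (a), (b), and (c) of Theorem \ref{main2}, with $\Lambda$ and $\theta$ independent of $t$. Choose $t$ so large that $\ell_t\leq\ell_0$, and take $g=\widehat g_t$.
\end{proof}

\section{Persistence of the totally geodesic product}\label{rigid}

We now prove Theorem \ref{main2}. It is enough to show that if $g_j$ are smooth non-negatively curved metrics with $g_j\rightarrow g$ in $C^3$, then the conclusion holds for $g_j$ when $j$ is large.

Throughout, $C$ denotes a constant depending only on $d$ and $\Lambda$, while $C'$ may also depend on $g$, but not on $j$. The symbol $o(1)$ denotes a quantity tending uniformly to $0$ as $j\rightarrow\infty$, and $\|\cdot\|$ is the $L^2$ norm. We write $h$ for the metric of $\Sigma$ and $t\in\R/\ell\Z$ for its first coordinate. Our convention is that $\langle R(x,y)y,x\rangle$ is the sectional curvature of an orthonormal pair $x,y$.

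\subsection{A minimal submanifold and a harmonic vector field}

By (c), a normal field $\xi$ on $\Sigma$ satisfies $\theta|\xi(t,y)|\leq\int_0^\ell|\nabla_{\partial_t}\xi|(t',y)\,dt'$. Therefore $\theta\|\xi\|\leq\ell\|\nabla\xi\|$, and the second variation of the volume of $\Sigma$ is at least
$$(\theta^2/\ell^2-d\Lambda)\|\xi\|^2.$$
We require $\ell_0^2<\theta^2/(d\Lambda)$, so that the Jacobi operator of $\Sigma$ is invertible.

By the implicit function theorem (compare \cite{Wh}), for large $j$ there is a submanifold $\Sigma_j$, minimal for $g_j$, which is the graph of a normal field tending to $0$ in $C^{2,\alpha}$. By elliptic regularity, $\Sigma_j$ is smooth. Since $g_j\rightarrow g$ in $C^3$, Schauder estimates bound these normal fields in $C^{3,\alpha}$, so they tend to $0$ in $C^3$. We identify $\Sigma_j$ with $\Sigma$. The induced metrics $h_j$ then converge to $h$ in $C^2$, and the second fundamental forms $\II$ converge to $0$ in $C^1$.

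Let $X$ be the vector field dual to the $h_j$-harmonic $1$-form in the class $[dt]$. Then $\dv X=0$, and Schauder estimates give $X\rightarrow\partial_t$ in $C^1$. From now on, the geometric quantities are those of $g_j$ and $\Sigma_j$, and we suppress the index $j$. Define
$$\beta=\II(X,\cdot)\quad\text{and}\quad k=\sum_i\langle R(X,e_i)e_i,X\rangle,$$
where $R$ is the curvature tensor of $M$ and $\{e_i\}$ is an orthonormal basis of $T\Sigma_j$. Thus $\beta$ is a $1$-form with values in the normal bundle, and each term of $k$ is non-negative. Note that $|X|=1+o(1)$, and that $|\nabla X|$, $|\II|$, $|\beta|$, and $|\nabla\beta|$ are all $o(1)$.

Since $\Sigma_j$ is minimal, the Gauss equation gives $\operatorname{Ric}_{\Sigma_j}(X,X)=k-|\beta|^2$. So Bochner's formula becomes
\begin{equation}\label{bochner}
\|\nabla X\|^2+\int_{\Sigma_j}k=\|\beta\|^2.
\end{equation}
We will show that $\beta=0$, by estimating $\nabla_X\beta$ from above and from below.

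\subsection{The upper estimate}

\begin{proposition}\label{upper}
For large $j$, we have $\|\nabla_X\beta\|\leq C\|\beta\|$.
\end{proposition}

\begin{proof}
Put $\rho(y)=(\nabla_X\beta)(y)-(\nabla_y\beta)(X)$. We have
$$(\nabla_x\beta)(y)=(\nabla_x\II)(X,y)+\II(\nabla_xX,y).$$
The Codazzi equation $(\nabla_x\II)(y,z)-(\nabla_y\II)(x,z)=(R(x,y)z)^\bot$, together with $\operatorname{tr}\II=0$, therefore gives
\begin{align*}
\rho(e_i)&=(R(X,e_i)X)^\bot+O(|\II||\nabla X|),\\
\dv\beta&=\sum_i(R(e_i,X)e_i)^\bot+O(|\II||\nabla X|).
\end{align*}

Here is where non-negative curvature is needed. For each vector $x$, the operator $R(\cdot,x)x$ on the tangent space of $M$ is symmetric and positive semi-definite, with norm at most $\Lambda|x|^2$. Hence
\begin{equation}\label{gradient}
|R(y,x)x|^2\leq\Lambda|x|^2\langle R(y,x)x,y\rangle.
\end{equation}
Using this with $(x,y)=(X,e_i)$ and with $(x,y)=(e_i,X)$, and then using \eqref{bochner}, we find
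\begin{equation}\label{rho}
\|\rho\|+\|\dv\beta\|\leq C\Big(\int k\Big)^{1/2}+o(1)\|\nabla X\|\leq C\|\beta\|.
\end{equation}

Now let $\eta=\beta(X)$, a normal field. Then $\nabla_X\beta=\rho+\nabla\eta-\beta\circ\nabla X$. Taking the inner product with $\nabla_X\beta$ and integrating by parts gives
$$\|\nabla_X\beta\|^2=\int\langle\nabla_X\beta,\rho-\beta\circ\nabla X\rangle-\int\langle\dv(\nabla_X\beta),\eta\rangle.$$
By \eqref{rho}, the first integral is at most $C\|\nabla_X\beta\|\|\beta\|$.

For the second, the Gauss and Ricci equations bound the curvatures of the tangent and normal bundles of $\Sigma_j$ by $C$. Commuting derivatives therefore yields
$$|\dv(\nabla_X\beta)-\nabla_X\dv\beta|\leq C|\beta|+C|\nabla X||\nabla\beta|.$$
As $|\nabla\beta|=o(1)$ and $\|\nabla X\|\leq\|\beta\|$, the right side has $L^2$ norm at most $C\|\beta\|$. Since $\dv X=0$,
$$-\int\langle\nabla_X\dv\beta,\eta\rangle=\int\langle\dv\beta,\nabla_X\eta\rangle,$$
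and $|\nabla_X\eta|\leq C|\nabla_X\beta|+o(1)|\beta|$. Using \eqref{rho} once more, we conclude that
$$\|\nabla_X\beta\|^2\leq C\|\nabla_X\beta\|\|\beta\|+C\|\beta\|^2,$$
and the proposition follows.
\end{proof}

\subsection{The lower estimate}

We would like to apply (c) along the orbits of $X$. These orbits need not be closed, and hypothesis (a) is used to control their failure to close up. Let $\varphi_s$ be the flow of $X$. It preserves the volume of $h_j$, and converges in $C^1$, for bounded $s$, to translation by $s$ in the circle factor.

\begin{lemma}\label{drift}
For large $j$, there are a number $\tau=\ell+o(1)$ and a vector field $V$ on $\Sigma$, tending to $0$ in $C^1$, such that
$$\varphi_\tau(p)=\exp^h_pV(p)\quad\text{and}\quad\|V\|\leq C'\|\nabla X\|.$$
\end{lemma}

\begin{proof}
For $\tau$ in a small fixed interval around $\ell$, write $\varphi_\tau(p)=\exp^h_pV_\tau(p)$. The continuous function $\tau\mapsto\int h(V_\tau,\partial_t)\,d\operatorname{vol}_h$ converges uniformly to $(\tau-\ell)\operatorname{vol}(\Sigma,h)$. So it has a zero $\tau=\ell+o(1)$, and $V=V_\tau$ tends to $0$ in $C^1$.

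By (a), the Killing fields of $(\Sigma,h)$ are the multiples of $\partial_t$. Thus $V$ is orthogonal to all of them. The operator $V\mapsto\mathcal L_Vh$ has injective symbol, so we have Korn's inequality
$$\|V\|+\|\nabla V\|\leq C'\|\mathcal L_Vh\|.$$
The metrics $h_j$ converge to $h$ in $C^2$, and $V$ tends to $0$ in $C^1$. Taylor's formula therefore gives the pointwise estimate
$$|\varphi_\tau^\ast h_j-h_j-\mathcal L_Vh|\leq o(1)(|V|+|\nabla V|).$$
Absorbing the right side into Korn's inequality, we obtain $\|V\|\leq C'\|\varphi_\tau^\ast h_j-h_j\|$. Finally,
$$\varphi_\tau^\ast h_j-h_j=\int_0^\tau\varphi_s^\ast(\mathcal L_Xh_j)\,ds,$$
and this has $L^2$ norm at most $C'\|\nabla X\|$.
\end{proof}

\begin{proposition}\label{lower}
For large $j$, we have $\frac\theta2\|\beta\|\leq2\ell\|\nabla_X\beta\|+o(1)\|\beta\|$.
\end{proposition}

\begin{proof}
For $p\in\Sigma_j$, consider the loop which follows $X$ from $p$ to $\varphi_\tau(p)$, and then returns to $p$ along the short $h$-geodesic. As $j\rightarrow\infty$, these loops converge to the circles of $\Sigma$, and the tangent and normal connections converge in $C^0$. So the holonomy of the loop on normal-valued $1$-forms converges, uniformly in $p$, to $\operatorname{id}\otimes P$. By (c), for large $j$ it moves each element $b$ by at least $\frac\theta2|b|$. Applying this to $b=\beta(p)$ gives
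$$\frac\theta2|\beta(p)|\leq\int_0^\tau|\nabla_X\beta|(\varphi_s(p))\,ds+2|V(p)|\sup|\nabla\beta|.$$
Since the flow preserves volume, taking $L^2$ norms gives
$$\frac\theta2\|\beta\|\leq\tau\|\nabla_X\beta\|+o(1)\|V\|.$$
By Lemma \ref{drift} and \eqref{bochner}, $\|V\|\leq C'\|\beta\|$, which completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Let $C$ be the constant of Proposition \ref{upper}, and require in addition that $\ell_0\leq\theta/(8C)$. This depends only on $d$, $\Lambda$, and $\theta$. Propositions \ref{upper} and \ref{lower} give
$$\frac\theta2\|\beta\|\leq\left(\frac\theta4+o(1)\right)\|\beta\|.$$
Hence $\beta=0$ for large $j$. By \eqref{bochner}, $X$ is parallel and $k=0$. In particular, every plane tangent to $\Sigma_j$ and containing $X$ has zero curvature in $M$. By Lemma \ref{drift}, $\varphi_\tau$ is the identity.

The parallel $1$-form dual to $X$ is the differential of a submersion $F:\Sigma_j\rightarrow\R/\ell\Z$ which is $C^1$ close to $t$. Its fibers are thus diffeomorphic to $N$. We have $F\circ\varphi_s=F+s|X|^2$, and $\tau|X|^2$ is a multiple of $\ell$ which is close to $\ell$, so it equals $\ell$. It follows that the flow identifies $\Sigma_j$ isometrically with the product of a circle and a fiber of $F$.

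It remains to show that $\Sigma_j$ is totally geodesic. Let $y$ be tangent to $\Sigma_j$. Since $k=0$, \eqref{gradient} gives $R(X,y)y=0$. Since $X$ is parallel and $\II(X,\cdot)=0$, the Codazzi equation gives
$$(\nabla_X\II)(y,y)=(\nabla_y\II)(X,y)+(R(X,y)y)^\bot=0.$$
Parallel transport around an orbit of $X$ is the identity on $T\Sigma_j$. Therefore $\II(y,y)$ is fixed by the normal holonomy of the orbit. For large $j$, this holonomy is close to $P$ and fixes no non-zero vector. So $\II=0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Au} T.~Aubin, M\'etriques riemanniennes et courbure, \textit{J. Differential Geom.} 4 (1970), 383--424.

\bibitem{BDS} J.-P.~Bourguignon, A.~Deschamps and P.~Sentenac, Conjecture de H.~Hopf sur les produits de vari\'et\'es, \textit{Ann. Sci. \'Ecole Norm. Sup.} (4) 5 (1972), 277--302.

\bibitem{BH} S.~Brendle and P.-K.~Hung, A metric on $S^2\times S^2$ with positive sectional curvature, preprint (2026).

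\bibitem{Ch} J.~Cheeger, Some examples of manifolds of nonnegative curvature, \textit{J. Differential Geom.} 8 (1973), 623--628.

\bibitem{CG} J.~Cheeger and M.~Gromov, Collapsing Riemannian manifolds while keeping their curvature bounded I, \textit{J. Differential Geom.} 23 (1986), 309--346.

\bibitem{DV} J.~DeVito, Three new almost positively curved manifolds, arXiv preprint (2015).

\bibitem{Eh} P.~Ehrlich, Metric deformations of curvature I: Local convex deformations, \textit{Geom. Dedicata} 5 (1976), 1--23.

\bibitem{GL} M.~Gao and Y.~Liu, Quasipositive and almost positive sectional curvature on finite quotients of Wallach spaces, arXiv:2611.12029.

\bibitem{GFL1} S.~Guo, E.~X.~Fang and J.~Lu, A metric with positive sectional curvature on $S^2\times S^3$, arXiv:2608.22133.

\bibitem{GFL2} S.~Guo, E.~X.~Fang and J.~Lu, A metric with positive sectional curvature on $S^3\times S^3$, arXiv:2609.11980.

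\bibitem{Ke} M.~Kerin, On the curvature of biquotients, \textit{Math. Ann.} 352 (2012), 155--178.

\bibitem{On} B.~O'Neill, The fundamental equations of a submersion, \textit{Michigan Math. J.} 13 (1966), 459--469.

\bibitem{Ou} Z.~Ouyang, A positively curved metric on the Gromoll--Meyer sphere, arXiv:2609.11484.

\bibitem{PW} P.~Petersen and F.~Wilhelm, Examples of Riemannian manifolds with positive curvature almost everywhere, \textit{Geom. Topol.} 3 (1999), 331--367.

\bibitem{Wh} B.~White, The space of minimal submanifolds for varying Riemannian metrics, \textit{Indiana Univ. Math. J.} 40 (1991), 161--200.

\bibitem{Wi} B.~Wilking, Manifolds with positive sectional curvature almost everywhere, \textit{Invent. Math.} 148 (2002), 117--141.

\bibitem{Zi} W.~Ziller, Examples of Riemannian manifolds with non-negative sectional curvature, \textit{Surv. Differ. Geom.} 11 (2007), 63--102; arXiv:math/0701389.

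\end{thebibliography}

\end{document}
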